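\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}

\title{A multiscale weighted energy for bounding the rate of mixing by flows of bounded variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cost of stirring a fluid can be measured by the space-time integral $M$ of the modulus of the velocity gradient. Bressan conjectured that mixing to scale $\varepsilon$ requires $M\gtrsim|\log\varepsilon|$. Bou-Rabee and Cooperman have recently shown that a factor $\log|\log\varepsilon|$ can be saved. The general lower bounds known to us are of inverse tower type for divergence-free fields, and are only qualitative for the nearly incompressible fields of Bressan's formulation.

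We prove that $M\gtrsim|\log\varepsilon|^{\gamma}$ for every nearly incompressible flow, where $\gamma>0$ depends only on the dimension. The cost of mixing therefore lies between two powers of the logarithm. We also obtain an explicit modulus of continuity for such flows, and a logarithmic stability estimate for divergence-free fields of bounded variation. The proof shares two features with the weighted dynamic isoperimetry of Froyland and Kwok: mass is transported with the flow, and the boundary energy of a tracer is summed over a family of geometries. The best value of $\gamma$ remains open.
\end{abstract}

\section{Introduction}

How finely a flow can mix a tracer depends on how much the flow deforms the fluid. Bressan \cite{Br1} proposed the $L^1$ norm of the velocity gradient as a measure of deformation, and conjectured that the cost of mixing to scale $\varepsilon$ is at least of order $|\log\varepsilon|$. This order is attained by simple self-similar constructions. Crippa and De Lellis \cite{CDL} proved the analogous bound when the gradient is measured in $L^p$, $p>1$; see also \cite{Se,IKX}. Their argument uses the maximal function and does not reach $p=1$. The conjectured bound holds for Hardy space gradients \cite{HSSS} and for flows that are shears at each time \cite{Co}. In general it is false: Bou-Rabee and Cooperman \cite{BC} have constructed incompressible flows whose cost is of order $|\log\varepsilon|/\log|\log\varepsilon|$.

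Much less is known about lower bounds for $p=1$. That the cost tends to infinity follows, for divergence-free fields, from Ambrosio's well-posedness theorem for fields of bounded variation (BV) \cite{Am}. For nearly incompressible fields it follows from the solution by Bianchini and Bonicatto \cite{BB} of Bressan's compactness conjecture \cite{Br2}. Neither theorem gives a rate. Nguyen \cite{Ng} obtained Lagrangian estimates for BV fields, but these are not uniform over fields of a given cost. Huysmans and Said \cite{HS} quantified Ambrosio's argument for divergence-free fields, and their bound on $1/\varepsilon$ is an iterated exponential whose height grows with the cost. To our knowledge this is the best general estimate. It leaves open whether the mixing scale can decay doubly exponentially in the cost, or even faster.

Our approach has a parallel in the study of coherent sets. Froyland and Kwok \cite{FK}, extending \cite{Fr2}, treat dynamics that does not preserve volume by separating mass from geometry. The mass density is pushed forward by the dynamics, the metrics may be chosen freely, and a material set is judged by its weighted boundary size, averaged over the resulting family of geometries. They link this average to the energy lost under local averaging normalised by mass, of the form $P(\rho f)/P\rho$ \cite{Fr1}. We use this normalisation to allow for changes of volume, and work at finite resolution, with a family of geometries indexed by scale and adapted to the tracer. \emph{We obtain a mixing estimate that (i) is polynomial in $|\log\varepsilon|$, (ii) uses only the $L^1$ norm of the velocity gradient, and (iii) does not require volume preservation or any separate bound on the divergence.}

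To state the result, let $b$ be a smooth time-dependent vector field on $\T^d$ whose flow changes volumes by at most a fixed factor, and put
\begin{equation}\label{eq:M}
M=\int_0^T\!\!\int_{\T^d}|\nabla b|\,dx\,dt .
\end{equation}
We show that if the flow mixes half of the torus to a small scale $\varepsilon$, then
\begin{equation}\label{eq:intro}
M\ge c\,|\log\varepsilon|^{\gamma},\qquad \gamma=\gamma(d)>0 .
\end{equation}
Equivalently, the mixing scale is at least $\exp(-C(1+M)^{1/\gamma})$. By \cite{BC} one cannot take $\gamma=1$. Our exponent is small, and we have not optimised it.

The proof constructs an energy $\cE$, a sum of $N$ weighted boundary energies at widely separated scales. Mixing increases $\cE$ by an amount of order $N$. The rate of change of each summand is essentially $\int\nabla b:\Phi$ for a bounded matrix field $\Phi$, which we call a stress. Adding the bounds on the individual stresses gives $|\cE'|\lesssim N\|\nabla b\|_{L^1}$, which says nothing. We instead choose the geometry at each scale so that its stress does not point along the sum of the earlier stresses. The sum is then $o(N)$ in $L^\infty$.

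Several ingredients have antecedents. Elongated kernels were used for BV fields by Bouchut \cite{Bo} and Ambrosio \cite{Am}, and cylinders adapted to the flow by Bianchini and Bonicatto \cite{BB}. The distinction between rank-one and other matrices goes back to Alberti \cite{Al}, and our use of ellipticity for the latter follows De Philippis and Rindler \cite{DR}. Keeping a sum bounded by controlling the radial part of each increment is the idea of Blackwell's approachability theorem \cite{Bl} and of Uchiyama's construction in BMO \cite{Uc}. Stabilising a sequential choice by adding noise goes back to Hannan \cite{Ha}. None of these results is assumed in the proof of \eqref{eq:intro}.

Section \ref{sec:primer} collects notation. Section \ref{sec:problem} states the main theorem and derives its consequences. Section \ref{sec:stress} introduces the weighted averages and their stresses, and Section \ref{sec:chain} combines them by means of a Markov chain. The remaining proofs are in the appendices.

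\section{Primer on weighted averages}\label{sec:primer}

Let $d\ge2$, and regard functions on $\T^d=\R^d/\mathbb Z^d$ as periodic functions on $\R^d$. Let $b\in C^\infty([0,T]\times\T^d;\R^d)$ have flow $X_t$, and let $\rho(t,\cdot)$ be the density of the push-forward of Lebesgue measure by $X_t$. We call $b$ \emph{$\kappa$-nearly incompressible} if
\[
\kappa^{-1}\le\rho\le\kappa .
\]
A \emph{tracer} is a function $f_t=f_0\circ X_t^{-1}$ with $|f_0|\le1$. We usually omit the variable $t$. Write $D=\partial_t+b\cdot\nabla$. For a smooth tracer, $Df=0$, and both $\rho$ and $\rho f$ solve the continuity equation with velocity $b$. Also $\frac{d}{dt}\int\rho U=\int\rho\,DU$ for every smooth $U$.

Matrices carry the Frobenius inner product $g:g'$ and norm $|g|$, and $(\nabla b)_{ij}=\partial_jb_i$. Put $m(t)=\|\nabla b(t)\|_{L^1(\T^d)}$, so that $M=\int_0^Tm\,dt$. Define
\[
b_r(w)=\fint_{B(w,r)}b,\qquad s_r(w)=\fint_{B(w,r)}|\nabla b|,\qquad \bar s_r=\int_0^1s_{\theta r}\,d\theta .
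\]
Both $s_r$ and $\bar s_r$ have integral $m$ over $\T^d$. Integration along segments and the Poincar\'e inequality give
\begin{equation}\label{eq:poincare}
|b-b_r|\le r\bar s_r,\qquad \fint_{B(w,r)}|b-b_r(w)|\le Crs_r(w).
\end{equation}

Fix a smooth radial probability density $P$ supported in the unit ball. We write $P_r$ both for $r^{-d}P(\cdot/r)$ and for convolution with this function. The average of $f$ normalised by mass, as in \cite{Fr1,FK}, is
\begin{equation}\label{eq:round}
u=\frac{P_\ell(\rho f)}{P_\ell\rho}.
\end{equation}
If $f$ is the indicator of a set with smooth boundary, then as $\ell\to0$ the energy $\int\rho(f-u)^2$ is asymptotic to a constant times $\ell$ times the $\rho$-weighted size of that boundary. We regard this energy as a boundary size at resolution $\ell$.

\subsection{Motion along parallel lines}\label{sec:example}

Suppose that $b=\beta(t,x)a$ for a fixed unit vector $a$. Particles remain on lines parallel to $a$, and the integral of $\rho$ between two particles on such a line is conserved. Let $u(t,w)$ be the $\rho$-weighted average of $f$ over the segment that starts at $w$, points in the direction $a$, and has \emph{mass} $\ell$. This segment always consists of the same particles, so $Du=0$ and the energy $\int\rho(f-u)^2$ is constant.

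This holds however large $\nabla\beta$ may be, and it covers compression as well as shear. Thus a geometry built from the transported mass can be insensitive to all velocity gradients of the form $a\otimes\xi$. In Section \ref{sec:stress} we thicken the segment so as to treat general fields.

\section{The mixing problem for nearly incompressible flows}\label{sec:problem}

\begin{definition}
The \emph{modulus} of $f\in L^2(\T^d)$ at scale $r$ is
\[
\omega(f,r)=\sup_{|z|\le r}\int_{\T^d}|f(x+z)-f(x)|^2\,dx .
\]
For $\alpha\in(0,1/2)$, a set is \emph{$\alpha$-mixed to scale $\varepsilon$} if it occupies a fraction between $\alpha$ and $1-\alpha$ of every ball of radius $\varepsilon$.
\end{definition}

\begin{theorem}[Quantitative mixing bound]\label{thm:main}
There is $\gamma=\gamma(d)>0$, and for each $\kappa\ge1$ there is $C=C(d,\kappa)$, with the following property. If $b$ is smooth and $\kappa$-nearly incompressible, $f$ is a measurable tracer, and $0<r<R\le1$, then
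\begin{equation}\label{eq:main}
\omega(f_T,r)\le C\,\omega(f_0,R)+\frac{C(1+M)}{(\log(R/r))^{\gamma}} .
\end{equation}
\end{theorem}
\begin{proof}
See Appendix \ref{app:main}.
\end{proof}

\begin{corollary}[Cost of mixing]\label{cor:cost}
Let $\Omega=\{x\in\T^d:0<x_1<1/2\}$. There are $c,\varepsilon_0>0$, depending only on $d,\kappa,\alpha$, such that the following holds. If $b$ is smooth and $\kappa$-nearly incompressible and $X_T(\Omega)$ is $\alpha$-mixed to scale $\varepsilon\le\varepsilon_0$, then $M\ge c|\log\varepsilon|^\gamma$.
\end{corollary}
\begin{proof}
Take $f_0=\mathbf 1_\Omega$, so that $\omega(f_0,R)\le2R$. For every $x$, the average of $|f_T(x+z)-f_T(x)|^2$ over $|z|\le\varepsilon$ is at least $\alpha$. Hence $\omega(f_T,\varepsilon)\ge\alpha$. Fix $R$ with $2CR\le\alpha/2$ and apply \eqref{eq:main}.
\end{proof}

\subsection{Regularity and stability of the flow}

The next two estimates are BV counterparts of the regularity and stability estimates proved in \cite{CDL} for $W^{1,p}$ fields with $p>1$.

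\begin{corollary}\label{cor:reg}
If $b$ is smooth and $\kappa$-nearly incompressible, then for $0<|z|\le1/2$,
\[
\int_{\T^d}\dist\big(X_T(x+z),X_T(x)\big)^2dx\le C(d,\kappa)\,(1+M)\,\big|\log|z|\big|^{-\gamma(d)} .
\]
\end{corollary}
\begin{proof}
The reversed field $-b(T-t,x)$ is $\kappa^2$-nearly incompressible and carries $f_0$ to $f_0\circ X_T$. Apply \eqref{eq:main} to it with $r=|z|$ and $R=|z|^{1/2}$, taking for $f_0$ the functions $\cos2\pi x_i$ and $\sin2\pi x_i$.
\end{proof}

By the Kolmogorov--Riesz theorem, the maps $X_T$ with given $\kappa$ and bounded $M$ form a precompact set in measure. This is a quantitative form, on the torus, of the compactness theorem of \cite{BB}.

\begin{corollary}\label{cor:stab}
Let $b,b'$ be smooth and divergence-free, with costs $M,M'$ and flows $X,X'$. If $\|b-b'\|_{L^1([0,T]\times\T^d)}\le\varepsilon\le1/2$, then
\[
\int_{\T^d}\dist\big(X_T(x),X'_T(x)\big)^2dx\le C(d)\,(1+M+M')\,|\log\varepsilon|^{-\gamma(d+1)} .
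\]
\end{corollary}
\begin{proof}
Put $k=\lfloor1/\varepsilon\rfloor$. Choose a smooth $1/k$-periodic function $\chi:\T\to[0,1]$ with $|\chi'|\le Ck$ that equals $0$ on $[0,\frac1{4k}]$ and $1$ on $[\frac1{2k},\frac3{4k}]$. The field $((1-\chi(y))b+\chi(y)b',0)$ on $\T^d\times\T$ is divergence-free and has cost at most $M+M'+C$. Apply Corollary \ref{cor:reg} to it with $z=(0,\frac1{2k})$. For one quarter of the values of $y$, the two flows being compared are $X$ and $X'$.
\end{proof}

\begin{remark}
A divergence-free field $b\in L^1([0,T];BV(\T^d))$ has a unique regular Lagrangian flow, which is the limit in measure of the flows of its mollifications \cite{Am}. Mollification does not increase $M$. Theorem \ref{thm:main} and its corollaries therefore extend to such fields, with $\int|\nabla b|$ read as the total variation.
\end{remark}

\section{Weighted averages and their stresses}\label{sec:stress}

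From now on $b$ is $\kappa$-nearly incompressible and $f$ is a smooth tracer. Let $n$ be an integer that is large in terms of $d$ and $\kappa$, and put
\[
\delta=1/n,\qquad\eta=2^{-n}.
\]
The letter $C$ denotes constants depending only on $d$ and $\kappa$. A constant is \emph{tame} if it lies between $1$ and $Cn^p$, where $p$ depends only on $d$. The letters $K,K'$ denote tame constants, which may change from line to line. Only finitely many occur, so we may assume that $K\eta\le\delta$ for each of them.

\begin{definition}\label{def:regular}
A smooth field $U(t,w)$ is \emph{$\tau$-regular} if
\[
|U|+\tau|\nabla U|\le K,\qquad |(\partial_t+b_\tau\cdot\nabla)U|\le Ks_{K'\tau}.
\]
\end{definition}
Thus $U$ varies at length scale $\tau$, and along the flow it changes no faster than the fluid is deformed at that scale. Regularity of a family of fields is always understood with uniform constants.

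\subsection{Round averages and needle averages}

The \emph{round average} at scale $\ell$ is the function \eqref{eq:round}. The second kind of average is a thickened version of Section \ref{sec:example}.

\begin{definition}\label{def:needle}
Let $a$ be a unit vector, $h=\delta\ell$, $\lambda=P_h\rho$ and $F=P_h(\rho f)$. The \emph{needle average} $u$ at scale $\ell$ in direction $a$, and its length $\sigma\in[\ell/\kappa,\kappa\ell]$, are defined by
\[
\int_0^{\sigma(t,w)}\lambda(t,w+va)\,dv=\ell,\qquad u(t,w)=\frac1\ell\int_0^{\sigma(t,w)}F(t,w+va)\,dv .
\]
\end{definition}

Both averages satisfy $|u|\le1$ and, for every real number $c$,
\begin{equation}\label{eq:dom}
|u(w)-c|\le\kappa\int\big|P_h[\rho(f-c)]\big|(w+z)\,\nu(dz).
\end{equation}
For the round average, $h=\ell$ and $\nu$ is the point mass at $0$. For the needle average, $\nu$ is the uniform probability measure on the segment $[0,\kappa\ell]a$.

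The part of the tracer that lies between scales $r$ and $R$ near $w$ is measured by
\begin{equation}\label{eq:e}
e(w;R,r)=\min_{|c|\le1}\fint_{B(w,R)}\big|P_r[\rho(f-c)]\big|^2\le4\kappa^2 .
\end{equation}

\begin{proposition}\label{prop:stress}
Let $u$ be a round or needle average at scale $\ell$. Then $u$ is $\ell$-regular, and there is an $\ell$-regular matrix field $\Phi$ with the following properties.
\begin{enumerate}
\item For every $r\ge\eta^{-2}\ell$, one has $\big|P_r[\rho D(f-u)^2-\nabla b:\Phi]\big|\le C\delta s_{2r}$.
\item For a needle average in direction $a$, one has $a^\top\Phi=0$.
\item For a round average, one has $|\Phi|\le K\big(e(\cdot\,;3\ell,\eta\ell)^{1/2}+\eta\big)$.
\end{enumerate}
\end{proposition}
\begin{proof}
See Appendix \ref{app:stress}.
\end{proof}

\subsection{A geometry for each matrix}

Given a matrix $g$, we seek an energy whose stress is almost orthogonal to $g$. If $g$ is nearly of rank one, a needle average will do. Otherwise we average the round energies over many scales and correct the stress by a divergence-free field. Different choices of $g$ give almost the same energy, unless the tracer oscillates in the range of scales concerned.

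\begin{proposition}\label{prop:block}
There is a tame integer $L$ with the following property. Let $0<r\le1$, and put
\[
r'=\eta^{2L+2}r,\qquad e=e(\cdot\,;2r,r'),\qquad W=\sum_{j\ge0:\ 2^{-j}r\ge r'}\bar s_{2^{-j}r}.
\]
For each $d\times d$ matrix $g$ there are a function $E_g(t,w)\in[0,4]$ and a matrix field $\Phi_g(t,w)$, smooth in $(t,w)$ uniformly in $g$ and Borel in $g$, such that
\begin{enumerate}
\item $\big|P_r[\rho E_g]-P_r[\rho E_0]\big|\le C(e+\eta)$;
\item $\big|P_r[\rho DE_g-\nabla b:\Phi_g]\big|\le C\delta s_{2r}$;
\item $|g:\Phi_g|\le C\delta|g|$;
\item $|\Phi_g|+r'|\nabla\Phi_g|\le K$ and $|D\Phi_g|\le KW$.
\end{enumerate}
Moreover $E_0=(f-u)^2$ for a needle average $u$ at scale $\eta^2r$.
\end{proposition}
\begin{proof}
See Appendix \ref{app:block}.
\end{proof}

\section{Geometry and probability: selecting the averages by a Markov chain}\label{sec:chain}

Fix $R\le1$ and put $r_k=\eta^{(2L+2)k}R$. Apply Proposition \ref{prop:block} with $r=r_k$, so that $r'=r_{k+1}$, and denote the resulting objects by $E_{k,g},\Phi_{k,g},e_k,W_k$. In this section and in Appendix \ref{app:main}, $K$ is one fixed tame constant. It is at least the constant in part 4 of that proposition, and at least the number of terms in $W_k$. Set
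\begin{equation}\label{eq:par}
\Lambda=K^2/\delta,\qquad N=\lceil(\Lambda/\delta)^2\rceil .
\end{equation}
Both numbers are tame.

One would like to take for $g$, at scale $r_k$, the sum of the stresses at all earlier scales. This sum depends on time, and differentiating the recursion that defines it loses a factor at every step. Adding noise removes this loss. Let $\zeta_0,\zeta_1,\dots$ be independent $d\times d$ matrices with independent standard Gaussian entries. For each fixed $(t,w)$, define a Markov chain by
\begin{equation}\label{eq:chain}
g_0=0,\qquad g_{k+1}=g_k+\Phi_{k,g_k}(t,w)+\Lambda\zeta_k .
\end{equation}
Let $p_k=p_k(dg;t,w)$ be the law of $g_k$, and write $\|\cdot\|$ for the total variation norm of a signed measure in the variable $g$.

\begin{lemma}\label{lem:chain}
At every $(t,w)$,
\begin{equation}\label{eq:sum}
\Big|\sum_{k=0}^{N-1}\int\Phi_{k,g}\,p_k(dg)\Big|\le C\delta N,
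\end{equation}
and for every $k$,
\begin{equation}\label{eq:sens}
r_k\|\nabla p_k\|\le\frac{CK}{\Lambda},\qquad \|Dp_k\|\le\frac K\Lambda\sum_{j<k}W_j .
\end{equation}
\end{lemma}
\begin{proof}
The sum in \eqref{eq:sum} equals $\mathbb Eg_N$. By parts 3 and 4 of Proposition \ref{prop:block},
\[
\mathbb E|g_{k+1}|^2\le\mathbb E|g_k|^2+C\delta\,\mathbb E|g_k|+K^2+d^2\Lambda^2 .
\]
Hence $Y=\max_{k\le N}(\mathbb E|g_k|^2)^{1/2}$ satisfies $Y^2\le C\delta NY+CN\Lambda^2$. This gives $Y\le C\delta N+C\Lambda\sqrt N\le C\delta N$.

For \eqref{eq:sens}, write $p_{k+1}=p_k\mathcal Q_k$, where $\mathcal Q_k(g,\cdot)$ is Gaussian with mean $g+\Phi_{k,g}(t,w)$ and covariance $\Lambda^2I$. Let $\partial$ be a directional derivative in $(t,w)$. Differentiating the Gaussian density gives $\|\partial\mathcal Q_k(g,\cdot)\|\le|\partial\Phi_{k,g}|/\Lambda$. Markov kernels do not increase total variation, so
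\[
\|\partial p_{k+1}\|\le\|\partial p_k\|+\Lambda^{-1}\sup_g|\partial\Phi_{k,g}| .
\]
Now use $\partial p_0=0$, part 4 of Proposition \ref{prop:block}, and $\sum_{j<k}r_{j+1}^{-1}\le2/r_k$.
\end{proof}

\begin{definition}
The \emph{multiscale weighted energy} of the tracer is
\begin{equation}\label{eq:energy}
\cE(t)=\sum_{k=0}^{N-1}\int_{\T^d}\int P_{r_k}[\rho E_{k,g}](t,w)\;p_k(dg;t,w)\,dw .
\end{equation}
\end{definition}

\begin{theorem}\label{thm:energy}
For all $t\in[0,T]$, one has $|\cE'(t)|\le C\delta N\,m(t)$.
\end{theorem}
\begin{proof}
See Appendix \ref{app:main}.
\end{proof}

The quotient $\cE/N$ is small when the tracer is smooth at scale $R$, and is of order one when the tracer is mixed at scale $r_N$. By Theorem \ref{thm:energy}, passing from the first state to the second costs at least a multiple of $1/\delta$. Since $\log(R/r_N)$ is bounded by a power of $1/\delta$, this gives Theorem \ref{thm:main}.

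\section{Conclusions}

We have shown that the cost of mixing to scale $\varepsilon$ by a nearly incompressible flow is at least a positive power of $|\log\varepsilon|$. In particular, doubly exponential mixing is impossible under an $L^1$ constraint on the velocity gradient. The same estimate gives explicit regularity bounds for nearly incompressible flows, and explicit stability bounds for divergence-free BV fields.

Transporting the mass, as in \cite{FK}, is what allows a single kind of average to absorb both shear and compression. The freedom to choose the geometry is what produces cancellation between scales. We have not determined the sharp order of the cost. In the plane it lies between $|\log\varepsilon|^\gamma$ and the upper bound $|\log\varepsilon|/\log|\log\varepsilon|$ of \cite{BC}.

\section*{Appendix}
\appendix

Appendices \ref{app:reg} and \ref{app:carleson} contain elementary tools. Appendices \ref{app:stress}--\ref{app:main} use them to prove the results stated above.

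\section{Regular fields}\label{app:reg}

\begin{lemma}\label{lem:calc}
\begin{enumerate}[(i)]
\item A $\tau$-regular field is $\tau'$-regular whenever $\tau/K\le\tau'\le K\tau$. The class of $\tau$-regular fields is closed under products, averages over a parameter, translations by $|z|\le K\tau$, and reciprocals of fields that are at least $1/K$.
\item Let $j\in\{1,2\}$, and let $\Xi(t,w;z_1,\dots,z_j)$ be smooth and vanish unless all $|z_i|\le K\tau$. Suppose that $\tau^{jd}\Xi$ is $\tau$-regular in $(t,w)$, uniformly in $z$, and that $|\nabla_z\Xi|\le K\tau^{-jd-1}$. If $\phi_i\in\{1,f\}$, then
\[
\int\Xi(t,w;z)\prod_{i=1}^j(\rho\phi_i)(t,w+z_i)\,dz
\]
is $\tau$-regular.
\item Let $U$ be $\ell$-regular and $\tau\ge\ell/K$. If $J$ is a smooth kernel supported in $B(0,\tau)$ with $|J|+\tau|\nabla J|\le K\tau^{-d}$, then $J*U$ is $\tau$-regular.
\item If $U$ is $\tau$-regular, then $|DU|\le K(s_{K'\tau}+\bar s_\tau)$.
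\end{enumerate}
\end{lemma}
\begin{proof}
If $B(w',r')\subset B(w,r)$, then $s_{r'}(w')\le(r/r')^ds_r(w)$. Together with \eqref{eq:poincare}, this gives
\[
|b_\tau(w)-b_{\tau'}(w+z)|\le K\tau s_{K'\tau}(w)
\]
for $\tau'$ and $z$ as in (i). Part (i) now follows from the product and chain rules.

For (ii), the continuity equation gives
\[
(\partial_t+b_\tau(w)\cdot\nabla_w)\big[(\rho\phi)(w+z)\big]=\divg_z\big[(b_\tau(w)-b(w+z))\,(\rho\phi)(w+z)\big].
\]
Integrate by parts in $z$ and use \eqref{eq:poincare}. The terms in which the derivative falls on $\Xi$ are bounded by hypothesis. The spatial gradient is treated in the same way, using $\nabla_w[(\rho\phi)(w+z)]=\nabla_z[(\rho\phi)(w+z)]$.

For (iii), we may assume $\ell\le\tau$, by (i). The bounds on $J*U$ and its gradient are immediate. Integration by parts gives
\begin{align*}
(\partial_t+b_\tau\cdot\nabla)(J*U)(w)={}&J*\big[(\partial_t+b_\ell\cdot\nabla)U+U\divg b_\ell\big](w)\\
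&+\int\nabla J(w-x)\cdot(b_\tau(w)-b_\ell(x))\,U(x)\,dx .
\end{align*}
The first term is at most $Ks_{K'\tau}(w)$, because $|\nabla b_\ell|\le s_\ell$ and $\int_{B(w,\tau)}s_r\le\int_{B(w,\tau+r)}|\nabla b|$ for every $r$. The second term is at most $Ks_{2\tau}(w)$, by \eqref{eq:poincare}.

Part (iv) follows from the first inequality in \eqref{eq:poincare}.
\end{proof}

\section{A Carleson estimate}\label{app:carleson}

\begin{lemma}\label{lem:carleson}
Let $(R_i,\tau_i)_{i\ge1}$ be positive numbers with $\tau_i\le R_i/4$ and $R_{i+1}\le2\tau_i$. For every ball $B$ of radius at least $R_1$,
\[
\sum_i\fint_Be(w;R_i,\tau_i)\,dw\le C .
\]
\end{lemma}
\begin{proof}
Put $V=(\rho,\rho f)$. In \eqref{eq:e}, choose $c$ so that $P_{\tau_i}[\rho(f-c)]$ has mean zero on $B(w,R_i)$. Then $|c|\le1$ and
\[
e(w;R_i,\tau_i)\le2\fint_{|z|\le R_i}\fint_{|z'|\le R_i}|P_{\tau_i}V(w+z)-P_{\tau_i}V(w+z')|^2\,dz\,dz' .
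\]
For $w\in B$, the right side involves only the values of $V$ on $3B$. By Plancherel's theorem on $\R^d$,
\[
\int_Be(w;R_i,\tau_i)\,dw\le C\int|\widehat{V\mathbf 1_{3B}}(\xi)|^2\min\{1,R_i^2|\xi|^2\}\min\{1,\tau_i^{-2}|\xi|^{-2}\}\,d\xi .
\]
The sum of these multipliers over $i$ is bounded. Indeed, the terms with $R_i|\xi|\le1$ and those with $\tau_i|\xi|\ge1$ are dominated by geometric series, and at most two other terms remain because $R_{i+2}\le\tau_i$. Finally, $\|V\mathbf 1_{3B}\|_2^2\le C|B|$.
\end{proof}

We shall also use the following inequality, valid for bounded $G$ and smooth compactly supported $\phi$:
\begin{equation}\label{eq:weak}
\Big|\int\phi\,G\Big|\le\int|\phi|\,|P_\tau G|+\tau\|G\|_\infty\|\nabla\phi\|_1 .
\end{equation}
It holds because $\|\phi-P_\tau\phi\|_1\le\tau\|\nabla\phi\|_1$.

\section{The proof of Proposition \ref{prop:stress}}\label{app:stress}

\subsection{The material derivative of an average}

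We first show that
\begin{equation}\label{eq:Du}
Du(w)=\int H(w,w-x)\cdot(b(w)-b(x))\,\rho(x)\big(f(x)-c(w)\big)\,dx+Z(w),
\end{equation}
where $H$, $c$ and $Z$ have the following properties.
\begin{enumerate}[(a)]
\item $H(w,z)$ vanishes for $|z|>(\kappa+1)\ell$, and $|\nabla_zH|\le K\ell^{-d-2}$.
\item The fields $u$, $c$ and $\ell^{d+1}H(\cdot,z)$ are $\ell$-regular, and $|c|\le1$.
\item $P_r|Z|\le C\delta s_{2r}$ for $r\ge\eta^{-2}\ell$.
\end{enumerate}
For $\phi\in\{1,f\}$ and any fixed vector $y$, the continuity equation gives
\begin{equation}\label{eq:comm}
D\big[P_h(\rho\phi)(w+y)\big]=\int\nabla P_h(w+y-x)\cdot(b(w)-b(x))\,(\rho\phi)(x)\,dx .
\end{equation}

For the round average, \eqref{eq:comm} and the quotient rule give \eqref{eq:Du} with
\[
H(w,z)=\frac{\nabla P_\ell(z)}{(P_\ell\rho)(w)},\qquad c=u,\qquad Z=0 .
\]
Property (a) is clear, and (b) follows from Lemma \ref{lem:calc}(i),(ii).

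For the needle average, put $w'=w+\sigma(w)a$ and $c(w)=F(w')/\lambda(w')$. Apply $D$ to the two integrals in Definition \ref{def:needle}, and subtract $c(w)$ times the first resulting identity from the second. The terms containing $D\sigma$ cancel. With $G(x)=\rho(x)(f(x)-c(w))$, we obtain
\[
\ell\,Du(w)=\int\!\!\int_0^{\sigma(w)}\nabla P_h(w+va-x)\cdot(b(w)-b(x))\,G(x)\,dv\,dx .
\]
Let $\Pi=I-a\otimes a$. The component $a\cdot\nabla P_h$ can be integrated exactly in $v$. This gives \eqref{eq:Du} with
\begin{align*}
H(w,z)&=\frac1\ell\int_0^{\sigma(w)}\Pi\nabla P_h(z+va)\,dv,\\
Z(w)&=\frac1\ell\int\big[P_h(w'-x)-P_h(w-x)\big]\,a\cdot(b(w)-b(x))\,G(x)\,dx .
\end{align*}
By the choice of $c$, one has $\int P_h(w'-x)G(x)\,dx=0$. We may therefore replace $b(w)$ by $b(w')$ in the term containing $P_h(w'-x)$. Hence
\[
|Z(w)|\le\frac C\ell\big(o(w)+o(w')\big),\qquad o(w):=\int P_h(z)\,|b(w)-b(w-z)|\,dz .
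\]
On each line parallel to $a$, the map $w\mapsto w'$ is increasing, with derivative $\lambda(w)/\lambda(w')\ge\kappa^{-2}$. For any centre $w_0$, it follows that
\[
\int_{B(w_0,r)}|Z|\le\frac C\ell\int_{B(w_0,r+\kappa\ell)}o\le\frac{Ch}\ell\int_{B(w_0,2r)}|\nabla b| .
\]
Since $h=\delta\ell$, this proves (c). Property (a) is again clear.

For (b), Lemma \ref{lem:calc}(i),(ii) shows that $\lambda$ and $F$ are $\ell$-regular. For fixed $v\in[0,\kappa\ell]$, so are the fields
\[
I_v(w)=\frac1\ell\int_0^v\lambda(w+v'a)\,dv',\qquad \frac1\ell\int_0^vF(w+v'a)\,dv',\qquad \frac{F(w+va)}{\lambda(w+va)},
\]
and their derivatives in $v$ are at most $K/\ell$. Implicit differentiation of $I_\sigma=1$ gives
\[
\partial\sigma=-\ell\,(\partial I_v)|_{v=\sigma}/\lambda(w')
\]
for every directional derivative $\partial$ in $(t,w)$. Thus $\sigma/\ell$ is $\ell$-regular. The chain rule now gives (b).

\subsection{The stress}

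Fix $w_0$ and put $\psi=P_r(w_0-\cdot)$. One has $\rho D(f-u)^2=-2\rho(f-u)Du$. We multiply by $\psi$, integrate, and insert \eqref{eq:Du}. By (c), the term $Z$ contributes at most $C\delta s_{2r}(w_0)$.

In the remaining term, replace $b$ by $\tilde b=P_{h_*}b$, where $h_*\le\ell$. By (a) and (b), the error is at most
\[
\frac K\ell\,r^{-d}\int_{B(w_0,3r/2)}|b-\tilde b|\le\frac{K'h_*}\ell\,s_{2r}(w_0).
\]
Choose $h_*=\delta\ell/K'$. Next write
\[
\tilde b(w)-\tilde b(x)=\int_0^1\!\!\int P_{h_*}\big((1-\theta)w+\theta x-y\big)\,\nabla b(y)\,(w-x)\,dy\,d\theta ,
\]
and define
\begin{align}
\Theta(y,w,x)&=-2H(w,w-x)\otimes(w-x)\int_0^1P_{h_*}\big((1-\theta)w+\theta x-y\big)\,d\theta,\notag\\
\Phi(y)&=\iint\Theta(y,w,x)\,\rho(w)\big(f(w)-u(w)\big)\,\rho(x)\big(f(x)-c(w)\big)\,dw\,dx .\label{eq:Phi}
\end{align}
The kernel $\Theta$ vanishes unless $|w-y|,|x-y|\le C\ell$. It is bounded by $K\ell^{-2d}$, and its gradients in $w$ and $x$ are bounded by $K\ell^{-2d-1}$.

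The remaining term is now $\int\psi(y)\nabla b(y):\Phi(y)\,dy$, except that $\psi$ is evaluated at $w$ rather than at $y$. Correcting this costs at most $K(\ell/r)s_{2r}(w_0)\le\delta s_{2r}(w_0)$. This proves part 1.

Expand the products in \eqref{eq:Phi}, and substitute $w=y+z_1$ and $x=y+z_2$. By (a), (b) and Lemma \ref{lem:calc}(i), each of the four terms has the form in Lemma \ref{lem:calc}(ii). Hence $\Phi$ is $\ell$-regular. For a needle average $a\cdot H=0$, which gives part 2.

For part 3, note that for a round average $\Theta$ vanishes unless $|w-y|\le2\ell$. Let $c_0$ attain the minimum in $e=e(y;3\ell,\eta\ell)$, and put $G=\rho(f-c_0)$. In \eqref{eq:Phi}, write
\[
\rho(w)(f(w)-u(w))=G(w)-\rho(w)(u(w)-c_0).
\]
By \eqref{eq:dom} and \eqref{eq:weak} with $\tau=\eta\ell$, one has $|u(w)-c_0|\le C(e^{1/2}+\eta)$ for $|w-y|\le2\ell$. This bounds the contribution of the second term. For the first term, fix $x$ and apply \eqref{eq:weak} with $\tau=\eta\ell$ to $\phi(w)=\Theta(y,w,x)(f(x)-u(w))$. This gives $|\int\phi G|\le K\ell^{-d}(e^{1/2}+\eta)$. Integrating over $|x-y|\le C\ell$ completes the proof. \qed

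\section{The proof of Proposition \ref{prop:block}}\label{app:block}

Put $\ell_i=\eta^{2i}r$ for $i\ge1$. Let $K_1$ be a tame bound for the stress of a needle average, uniform in direction and scale. Choose, in a Borel way, a unit left singular vector $a$ of $g$ belonging to its largest singular value, with $a=(1,0,\dots,0)$ for $g=0$. Put $\Pi=I-a\otimes a$.

\subsection{Matrices close to rank one}

Suppose that $|\Pi g|\le(\delta/K_1)|g|$. Let $u$ be the needle average at scale $\ell_1$ in direction $a$. Put $E_g=(f-u)^2$, and let $\Phi_g$ be the stress of $u$. Part 2 follows from Proposition \ref{prop:stress}. Since $\Phi_g=\Pi\Phi_g$, one has $|g:\Phi_g|=|\Pi g:\Phi_g|\le\delta|g|$, which is part 3.

\subsection{Matrices far from rank one}

Suppose that $|\Pi g|>(\delta/K_1)|g|$. Put $\hat g=g/|g|$ and $A=I-\hat g^\top\hat g$. The smallest eigenvalue of $A$ is $|\Pi\hat g|^2$, so
\[
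(\delta/K_1)^2I\le A\le I .
\]
For a scalar function $\phi$, define
\[
S[\phi]=\hat g\,(\Delta\phi\,I-\nabla^2\phi),\qquad\text{so that}\qquad \hat g:S[\phi]=A:\nabla^2\phi .
\]
The rows of $S[\phi]$ are divergence-free. We need the following local form of this fact. Apply the identity
\[
\int\psi\,(\partial_kb_i\,\partial_j\chi-\partial_jb_i\,\partial_k\chi)=-\int\chi\,(\partial_kb_i\,\partial_j\psi-\partial_jb_i\,\partial_k\psi)
\]
with $\chi=\partial_j\phi$, multiply by $\hat g_{ik}$, and sum over $i,j,k$. Taking $\psi=P_r(w_0-\cdot)$ gives
\begin{equation}\label{eq:null}
\big|P_r[\nabla b:S[\phi]]\big|\le Cr^{-1}\|\nabla\phi\|_\infty\,s_r .
\end{equation}

The function $P_{1/2}-P$ is radial and has mean zero. It therefore equals $\Delta\Gamma$ for a smooth radial $\Gamma$ supported in the unit ball. Put
\[
Q_\tau(z)=\frac{P_\tau(A^{-1/2}z)}{\sqrt{\det A}},\qquad \Gamma_\tau(z)=\frac{\tau^{2-d}\,\Gamma(A^{-1/2}z/\tau)}{\sqrt{\det A}} .
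\]
These kernels are supported in $B(0,\tau)$, and $Q_\tau$ is a probability density. They satisfy
\[
A:\nabla^2\Gamma_\tau=Q_{\tau/2}-Q_\tau,\qquad Q_\tau\le K\tau^{-d},\qquad |\nabla^j\Gamma_\tau|\le K\tau^{2-d-j}\quad(j\le3).
\]

Let $u_i$ be the round average at scale $\ell_i$, let $\Phi^i$ be its stress, and put $c_i=\hat g:\Phi^i$. Fix a tame $K_2$ with $|\nabla c_i|\le K_2/\ell_i$ for all $i$. Let $\tau_i$ be the largest number of the form $2^{-j}r$ that does not exceed $\delta\ell_i/K_2$. Define
\[
\phi_i=\sum_{\tau}\Gamma_\tau*c_i,
\]
where $\tau$ runs over the numbers $2^{-j}r$ in $[\tau_i,\eta r]$. Now set
\[
E_g=\frac1L\sum_{i=1}^L(f-u_i)^2,\qquad \Phi_g=\frac1L\sum_{i=1}^L\big(\Phi^i-S[\phi_i]\big).
\]
Summing a geometric series gives $|\nabla\phi_i|\le K\eta r$. Part 2 therefore follows from \eqref{eq:null} and Proposition \ref{prop:stress}.

The sum defining $A:\nabla^2\phi_i$ telescopes, so
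\[
\hat g:(\Phi^i-S[\phi_i])=(c_i-Q_{\tau_i/2}*c_i)+Q_{\eta r}*c_i .
\]
The bracket on the right has modulus at most $\delta$. For the last term, use part 3 of Proposition \ref{prop:stress}, the Cauchy--Schwarz inequality, and Lemma \ref{lem:carleson} with the pairs $(3\ell_i,\eta\ell_i)$. These give
\[
\frac1L\sum_{i=1}^L|Q_{\eta r}*c_i|(w)\le K\Big(\frac1L\sum_{i=1}^L\fint_{B(w,\eta r)}e(\cdot\,;3\ell_i,\eta\ell_i)\Big)^{1/2}+K\eta\le K_3(L^{-1/2}+\eta).
\]
Here $K_3$ is tame and does not depend on $L$ or $g$. The choice $L=\lceil(K_3/\delta)^2\rceil$ proves part 3.

\subsection{Regularity and comparison of the energies}

By Lemma \ref{lem:calc}(iii), each $(\nabla^2\Gamma_\tau)*c_i$ above is $\tau$-regular. In both cases, therefore, $\Phi_g$ is a sum of a tame number of fields, each of which is $\tau$-regular for some $\tau=2^{-j}r\in[r',\eta r]$. This gives the first bound in part 4. The second follows from Lemma \ref{lem:calc}(iv), because $K'\eta r\le r/4$ and $s_\tau\le C\bar s_{\tau'}$ whenever $2\tau\le\tau'\le4\tau$.

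It remains to prove part 1. Fix $w_0$, and let $c_0$ attain the minimum in $e=e(w_0;2r,r')$. Put
\[
\psi=P_r(w_0-\cdot),\qquad G=\rho(f-c_0),\qquad q=P_{r'}G .
\]
Let $u$ be any round or needle average at a scale $\ell\in[\ell_L,\ell_1]$. Then
\begin{equation}\label{eq:expand}
\int\psi\rho(f-u)^2-\int\psi\rho(f-c_0)^2=-2\int\psi\,(u-c_0)G+\int\psi\rho\,(u-c_0)^2 .
\end{equation}
Since $r'\le\eta^2\ell$, inequality \eqref{eq:weak} gives $|P_hG|\le P_h|q|+C\eta$ for $h\in\{\ell,\delta\ell\}$. By \eqref{eq:dom} and Jensen's inequality,
\[
\int\psi\,(u-c_0)^2\le C(e+\eta^2).
\]
Applying \eqref{eq:weak} again, with $\phi=\psi(u-c_0)$ and $\tau=r'$, gives
\[
\Big|\int\psi\,(u-c_0)G\Big|\le\int\psi\,|u-c_0|\,|q|+\frac{Kr'}\ell\le C(e+\eta).
\]
Thus \eqref{eq:expand} has modulus at most $C(e+\eta)$. Its second integral does not depend on $u$, and every $E_g$ is an average of functions $(f-u)^2$ of this kind. Part 1 follows. \qed

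\section{The proofs of Theorems \ref{thm:energy} and \ref{thm:main}}\label{app:main}

Lemma \ref{lem:carleson}, applied to the pairs $(2r_k,r_{k+1})$, gives
\begin{equation}\label{eq:carl}
\sum_{k\ge k_0}\fint_Be_k\le C\qquad\text{for every ball $B$ of radius at least $2r_{k_0}$.}
\end{equation}
Also $N\eta\le1$, because $N$ is tame.

\subsection{The derivative of the energy}

Let $\bar p_k=P_{r_k}p_k$, where the convolution is in $w$. Since $P$ is even,
\[
\cE=\sum_k\int_{\T^d}\rho\int E_{k,g}\,\bar p_k(dg)\,dw .
\]
Moreover,
\[
D\bar p_k(w)=P_{r_k}[Dp_k](w)+\mathcal C_k(w),\qquad
\mathcal C_k(w)=\int P_{r_k}(w-x)\,(b(w)-b(x))\cdot\nabla p_k(x)\,dx .
\]
It follows that $\cE'=\mathrm I+\mathrm{II}+\mathrm{III}$, where
\begin{align*}
\mathrm I&=\sum_k\iint P_{r_k}[\rho DE_{k,g}]\,p_k(dg)\,dw,\\
\mathrm{II}&=\sum_k\iint\rho E_{k,g}\,\mathcal C_k(dg)\,dw,\\
\mathrm{III}&=\sum_k\iint P_{r_k}[\rho E_{k,g}]\,Dp_k(dg)\,dw .
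\end{align*}

By part 2 of Proposition \ref{prop:block},
\[
\Big|\mathrm I-\int_{\T^d}\nabla b:\sum_k\int\Phi_{k,g}\,\bar p_k(dg)\,dw\Big|\le C\delta Nm .
\]
By \eqref{eq:sens}, $\|\bar p_k-p_k\|\le CK/\Lambda$. Replacing $\bar p_k$ by $p_k$ therefore costs at most $CNK^2m/\Lambda=C\delta Nm$. Now \eqref{eq:sum} gives $|\mathrm I|\le C\delta Nm$.

Since $\|b-b(\cdot-z)\|_{L^1}\le|z|m$, the first bound in \eqref{eq:sens} gives $\int\|\mathcal C_k\|\,dw\le CKm/\Lambda$. Hence $|\mathrm{II}|\le C\delta Nm$.

The signed measure $Dp_k$ has total mass zero, so in $\mathrm{III}$ we may subtract $P_{r_k}[\rho E_{k,0}]$ from the integrand. Part 1 of Proposition \ref{prop:block} and the second bound in \eqref{eq:sens} give
\begin{equation}\label{eq:III}
|\mathrm{III}|\le\frac{CK}\Lambda\sum_{j=0}^{N-1}\int_{\T^d}W_j\sum_{j<k<N}(e_k+\eta)\,dw .
\end{equation}
The function $W_j$ is a sum of at most $K$ terms $\bar s_\tau$, each with $\tau\ge r_{j+1}$. For such a term, Fubini's theorem gives
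\[
\int_{\T^d}\bar s_\tau\sum_{k>j}e_k\,dw=\int_0^1\!\!\int_{\T^d}|\nabla b(y)|\sum_{k>j}\fint_{B(y,\theta\tau)}e_k\;dy\,d\theta .
\]
At most $2+\log_2(1/\theta)$ indices $k>j$ have $2r_k>\theta\tau$, and each of them contributes at most $4\kappa^2$ to the inner sum. By \eqref{eq:carl}, the other indices contribute at most $C$ in total. The last display is therefore at most $Cm$. Inserting this in \eqref{eq:III} yields
\[
|\mathrm{III}|\le\frac{CK^2}\Lambda\,N(1+N\eta)\,m\le C\delta Nm .
\]
This proves Theorem \ref{thm:energy}. \qed

\subsection{The mixing estimate}

We may assume that $f_0$ is smooth. Indeed, mollifying $f_0$ does not increase $\omega(f_0,R)$, and the resulting tracers converge in $L^2$ at time $T$.

Write $E_{k,0}=(f-u_k)^2$, where $u_k$ is a needle average at scale $\eta^2r_k$. By \eqref{eq:carl} and periodicity, $\sum_k\int_{\T^d}e_k\le C$. Part 1 of Proposition \ref{prop:block} then gives, at every time,
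\begin{equation}\label{eq:compare}
\Big|\cE-\sum_{k=0}^{N-1}\int_{\T^d}\rho\,(f-u_k)^2\Big|\le C(1+N\eta)\le C .
\end{equation}

At time $0$, apply \eqref{eq:dom} with $c=f(w)$, followed by Jensen's inequality. Only translations of length at most $R$ occur, so
\[
\|f-u_k\|_2^2\le C\,\omega(f_0,R).
\]
At time $T$, the regularity of $u_k$ gives $r_N|\nabla u_k|\le\delta$ for $k<N$, because $r_N\le\eta^{2L}\cdot\eta^2r_k$. By the triangle inequality,
\[
\omega(f_T,r_N)\le8\|f-u_k\|_2^2+2\delta^2 .
\]
Sum these two estimates over $k$, and combine them with \eqref{eq:compare} and Theorem \ref{thm:energy}. Since $\rho$ is bounded above and below and $1/N\le\delta$, we obtain
\begin{equation}\label{eq:final}
\omega(f_T,r_N)\le C\,\omega(f_0,R)+C\delta(1+M).
\end{equation}

Finally, $\log(R/r_N)=N(2L+2)\,n\log2$ is tame. There are therefore $p=p(d)$ and $n_0=n_0(d,\kappa)$ such that, for all $n\ge n_0$, inequality \eqref{eq:final} holds and $\log(R/r_N)\le n^p$. Given $r<R$, take $n=\lfloor(\log(R/r))^{1/p}\rfloor$. If $n\ge n_0$, then $r\le r_N$, and \eqref{eq:final} gives \eqref{eq:main} with $\gamma=1/p$. If $n<n_0$, then $\log(R/r)$ is bounded in terms of $d$ and $\kappa$, and \eqref{eq:main} follows from $\omega\le4$. This proves Theorem \ref{thm:main}. \qed

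\end{document}
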